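\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\IPC}{\mathrm{IPC}}
\newcommand{\eps}{\varepsilon}

\title{Scaling limit for the random walk on the planar invasion percolation cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the simple random walk on the invasion percolation cluster of the triangular lattice has a scaling limit. The limit is a self-similar diffusion on a space obtained by gluing $\mathrm{CLE}_6$ gaskets at infinitely many pivotal points. We also obtain the scaling limit of the walk on the slightly supercritical infinite cluster, observed at the correlation length. The main step is to show that effective resistances are stable across the near-critical window.
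\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the slow diffusion of a random walk in a planar medium which is critical without being tuned, the Invasion Percolation Cluster (IPC). Our aim is to show that the walk has a scaling limit, and to describe it.

Invasion percolation \cite{WW} grows a cluster by always adding the cheapest site on its boundary. In the plane the result looks locally like the Incipient Infinite Cluster (IIC) \cite{Ja}, but the two laws are mutually singular \cite{DSV}. On the binary tree, Ben Arous, Cabezas and Fribergh \cite{BCF} found the scaling limits of the walks on both clusters, after projection on the backbone. Their limits have the same time scale and different families of traps. Their proof uses the conditional independence of the branches \cite{AGHS}, which has no counterpart on a lattice.

For critical percolation on a lattice, the problem goes back to de Gennes and to Kesten \cite{Ke1}. It has now been solved in two regimes. In high dimensions, after \cite{KN,BCF2}, the scaling limit of the walk was obtained by Blanc-Renaudie and Hutchcroft \cite{BH} and by Cabezas, Croydon and Fribergh \cite{CCF}. On the triangular lattice it was obtained by \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY}, whose theorem is our starting point.

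Much less is known about the walk on the planar IPC. Damron, Hanson and Sosoe \cite{DHS} proved, on the square lattice, that it is subdiffusive. Garban, Pete and Schramm \cite{GPS2,GPS3} constructed the scaling limits of near-critical and invasion percolation, and near-critical loop ensembles are studied in \cite{Yao}. These limits record crossings and curves, but not the resistances which govern a random walk. For slightly supercritical percolation in high dimensions, the exponents of the walk are studied in \cite{GHL}.

We prove here the convergence of the whole walk on the planar IPC, with no projection. We also treat the walk on the infinite cluster as $p\downarrow p_c$. Neither result can be transferred from criticality by a change of measure, because near-critical scaling limits are singular with respect to the critical one \cite{NW,Au}. Indeed, raising $p$ through the critical window at scale $n$ opens about $(n/m)^{5/4}$ sites which are pivotal at scale $m$, for every $m\le n$. Each of them may create a short circuit.

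We follow the strategy of \cite{CFN,GPS2}, which is to open only the finitely many sites that are pivotal at a macroscopic scale. For crossing events the other sites can be ignored, since none of them is pivotal. For resistances they all contribute, and the new point is to show that their total effect is small. The reason is that the opened sites of scale $m$ occupy a fraction $(m/n)^{3/4}$ of the boxes of side $m$. They are placed independently of the current, and each changes the energy of its box by a factor of order one. Making this precise requires lower bounds on near-critical resistances, which are themselves a consequence of stability. We prove the two together, by induction on the scale.

\section{Statement of Results}

\subsection{Results for the Invasion Percolation Cluster}

Let $\T$ be the triangular lattice with edges of unit length, and let $(U_v)_{v\in\T}$ be independent uniform labels in $[0,1]$. Start from the set $\{0\}$, and repeatedly add the site with the smallest label among the neighbors of the current set. The IPC is the set $\I$ of all sites which are eventually added. We regard it, like every set of sites in this paper, as an induced subgraph of $\T$. Let $(X^{\IPC}_k)_{k\ge0}$ be the simple random walk on $\I$ started at $0$. Convergence in law always refers to the annealed law.

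Let $q(n)$ and $a(n)$ be the orders of the effective resistance and of the volume of a critical cluster of diameter $n$, as in Theorem~\ref{t:crit} below. They are regularly varying, with indices $\zeta>0$ and $91/48$. Let $c_0$ be the mean degree of the origin in the IIC, and put
\[
T(n)=c_0\,a(n)\,q(n),\qquad d_w=\frac{91}{48}+\zeta .
\]
The main result is the following.

\begin{theorem}\label{t:walk}
There is a continuous process $Z^{\IPC}$ in the plane such that
\[
\big(N^{-1}X^{\IPC}_{\lfloor T(N)t\rfloor}\big)_{t\ge0}\longrightarrow (Z^{\IPC}_t)_{t\ge0}\qquad\text{as }N\to\infty,
\]
in law, for the topology of uniform convergence on compact sets. For every $b>0$ the process $(bZ^{\IPC}_{b^{-d_w}t})_{t\ge0}$ has the law of $Z^{\IPC}$, and $Z^{\IPC}_1\ne0$ almost surely.
\end{theorem}

The next theorem describes the limit. We write $R_\I$ for the effective resistance in $\I$ and $\#$ for the counting measure. The topology is recalled in Section~\ref{s:spaces}.

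\begin{theorem}\label{t:space}
As $N\to\infty$, the spaces $\big(\I,\ R_\I/q(N),\ \#/a(N),\ 0,\ v\mapsto v/N\big)$ converge in law, in the spatial Gromov--Hausdorff-vague topology, to a resistance metric space $(F,R,\mu,o,\varphi)$. The measure $\mu$ has full support. The process $Z^{\IPC}$ is the image under $\varphi$ of the diffusion associated with $(F,R,\mu)$ and started at $o$.
\end{theorem}

The proof shows how $F$ is built. One takes the gaskets of a $\mathrm{CLE}_6$, with their resistance metrics, and a Poisson process of pivotal points carrying opening times. One runs the invasion on this network, and glues the gaskets at the points which are opened.

It follows that the walk on the IPC has the same exponents as the walk at criticality.

\begin{corollary}\label{c:exp}
Let $p^{\I}_k$ denote the transition probabilities of the walk, given $\I$. As $k\to\infty$, in probability,
\[
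\frac{\log|X^{\IPC}_k|}{\log k}\to\frac{48}{91+48\zeta},\qquad
\frac{-2\log p^{\I}_{2k}(0,0)}{\log k}\to\frac{182}{91+48\zeta}.
\]
\end{corollary}

\subsection{Results for slightly supercritical percolation}

A site is \emph{$p$-open} if its label is at most $p$, and \emph{$p$-closed} otherwise. For $p>1/2$, let $C_\infty(p)$ be the infinite $p$-open cluster. The correlation length $L=L(p)$ is defined by $p=1/2+\theta(L)$, where $\theta(n)=n^{-3/4+o(1)}$ is the width of the critical window (see Section~\ref{s:perc}).

\begin{theorem}\label{t:super}
Condition on $0\in C_\infty(p)$, and let $X^p$ be the simple random walk on $C_\infty(p)$ started at $0$. As $p\downarrow1/2$, the spaces
\[
\big(C_\infty(p),\ R_{C_\infty(p)}/q(L),\ \#/a(L),\ 0,\ v\mapsto v/L\big)
\]
converge in law to a resistance metric space whose measure has full support. The processes $(L^{-1}X^p_{\lfloor T(L)t\rfloor})_{t\ge0}$ converge in law, uniformly on compact sets, to the image in the plane of the diffusion on that space.
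\end{theorem}

\begin{remark}
We do not determine $\zeta$. The restriction to the triangular lattice comes from Theorems~\ref{t:crit} and~\ref{t:piv}. Theorem~\ref{t:crit} is the only information on critical resistances that we use.
\end{remark}

\subsection{Organization of the paper}

Section~\ref{s:prelim} recalls the results on which we rely. Section~\ref{s:arms} studies the pivotal sites of the critical window. Section~\ref{s:res} contains the resistance estimates, and in particular the key Lemma~\ref{l:sprinkle}. In Section~\ref{s:conv} we deduce the convergence of near-critical resistances. The results for the IPC are proved in Section~\ref{s:ipc}, and Theorem~\ref{t:super} in Section~\ref{s:super}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation and percolation estimates}\label{s:perc}

From now on $|x-y|$ is the graph distance of $\T$, which is also used for diameters of sets of sites. We write $\Lambda_r(z)$ for the closed ball, $\Lambda_r=\Lambda_r(0)$, and $A(z;r,s)=\{v:r\le|v-z|\le s\}$. Paths are self-avoiding. For $m$ a power of $2$, a \emph{box of side $m$} is a tile of the dyadic partition of $\T$ into rhombi of $m\times m$ sites. For such a box $Q$, let $Q^{(k)}$ be the set of sites within distance $km$ of $Q$. Sums over $\ell$ or $m$ run over powers of $2$.

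An event holds \emph{with high probability} (whp) if its probability can be made arbitrarily close to one, uniformly over large $n$, by choosing the auxiliary constants in the order in which they appear.

A \emph{configuration} is a set of sites. The critical configuration is $\omega=\{v:U_v\le1/2\}$, and the words \emph{open} and \emph{closed} without a prefix refer to it. For a configuration $\xi$, let $\En_\xi(f)$ be the sum of $(f(u)-f(v))^2$ over the edges $uv$ of $\xi$, and put
\[
\C_\xi(A,B)=\inf\{\En_\xi(f):f|_A=1,\ f|_B=0\},\qquad R_\xi(x,y)=1/\C_\xi(x,y).
\]
Conductances increase with $\xi$. We will often use that
\begin{equation}\label{e:basic}
|f(x)-f(y)|^2\le R_\xi(x,y)\,\En_\xi(f),\qquad \En_\xi(f\vee g),\ \En_\xi(f\wedge g)\le\En_\xi(f)+\En_\xi(g).
\end{equation}

Let $\alpha_1(r,s)$ be the probability of an open crossing of $A(0;r,s)$. Let $\alpha_4(r,s)$ and $\alpha_6(r,s)$ be the probabilities that two, respectively three, distinct open clusters of this annulus cross it. These are the alternating arm probabilities. Put $\alpha_j(s)=\alpha_j(1,s)$. They are quasi-multiplicative, and their exponents are $5/48$, $5/4$ and $35/12$ \cite{LSW,SW,No}.

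Let $\theta(n)\asymp1/(n^2\alpha_4(n))$ be the normalization of the pivotal measures in \cite{GPS1}. It is regularly varying with index $-3/4$, so we may take it continuous and strictly decreasing. Put $p(n)=1/2+\theta(n)$. By the value of the four-arm exponent,
\begin{equation}\label{e:window}
\sum_{\ell\le r}\theta(n)\,\ell^2\alpha_4(\ell)\le C(r/n)^{2/3},\qquad r\le n .
\end{equation}
We use Kesten's near-critical theory \cite{Ke3,No} in the following form.
\begin{itemize}
\item[(K1)] On scales up to any fixed multiple of $n$, the RSW estimates hold for $p(n)$-open and $p(n)$-closed paths, and the $p(n)$-open one-arm probabilities are comparable to $\alpha_1$. Moreover $\Pb(0\in C_\infty(p(n)))\asymp\alpha_1(n)$.
\item[(K2)] For $r\ge n$, a $p(n)$-closed path joins $\Lambda_n$ to the boundary of $\Lambda_r$ with probability at most $Ce^{-cr/n}$. Hence, outside an event of probability $Ce^{-cr/n}$, the annulus $A(0;r,2r)$ contains a $p(n)$-open circuit around $0$ which belongs to $C_\infty(p(n))$.
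\end{itemize}
Two consequences are standard. By (K1) and the BK inequality, the maximal number of disjoint $p(n)$-open paths of diameter at least $cm$ in $Q^{(1)}$, for $Q$ of side $m\le n$, has exponential tails. Also, for $0<|u-v|\le n$,
\begin{equation}\label{e:two}
\Pb(u\text{ and }v\text{ have $p(n)$-open arms to distance }n)\le C\alpha_1(|u-v|)\,\alpha_1(n).
\end{equation}

\subsection{Convergence of spaces and of walks}\label{s:spaces}

We consider metric spaces which carry a measure and a continuous map to the plane. Compact spaces of this kind converge if they can be embedded isometrically in a common space, in such a way that the sets converge for the Hausdorff distance, the measures converge weakly, and $\varphi_n(x_n)\to\varphi(x)$ whenever $x_n\to x$. Rooted spaces converge in the spatial Gromov--Hausdorff-vague topology if the balls around the root converge, for almost every radius. We refer to \cite{BCK,Cr}.

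A sequence of random spaces is tight if, on each ball, the covering numbers, the mass and the supremum of the map are tight, and the maps are equicontinuous in probability. A compact space whose measure has full support is determined by its mass and by the law of the positions and mutual distances of points sampled from the measure \cite{DGP}.

\begin{theorem}[Croydon {\cite[Theorem 7.2]{Cr}}]\label{t:croydon}
Let $(G_n,o_n)$ be random rooted graphs with maps $\varphi_n$ to the plane. Suppose that $(G_n,R_{G_n}/q_n,\deg/b_n,o_n,\varphi_n)$ converges in law to $(F,R,\mu,o,\varphi)$, where $\mu$ has full support. Let $B_n(r)$ be the resistance ball of radius $rq_n$ around $o_n$, and suppose that for every $H$,
\begin{equation}\label{e:nonexp}
\lim_{r\to\infty}\liminf_{n\to\infty}\Pb\big(q_n\,\C_{G_n}(o_n,B_n(r)^c)\le1/H\big)=1 .
\end{equation}
If $X^n$ is the simple random walk on $G_n$ started at $o_n$, then $(\varphi_n(X^n_{\lfloor b_nq_nt\rfloor}))_{t\ge0}$ converges in law to the image under $\varphi$ of the Markov process associated with $(F,R,\mu)$.
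\end{theorem}

Under \eqref{e:nonexp} the limit is a recurrent, hence regular, resistance space, so this process is well defined (see \cite{Nod}). The theorem is stated in \cite{Cr} for exponential holding times, which are removed by the law of large numbers.

\subsection{Scaling limits at criticality}

We quote the convergence theorem of \cite{DMMY} in the form in which we need it. Only clusters which stay inside a ball appear, so the ambient domain plays no role.

\begin{theorem}[\DJ ankovi\'c, Markering, Miller and Yuan]\label{t:crit}
There are regularly varying functions $q$ and $a$, of indices $\zeta>0$ and $91/48$, with $a(n)\asymp n^2\alpha_1(n)$ and the following property. For $0<\rho<K$, list the open clusters $C\subset\Lambda_{Kn}$ of diameter at least $\rho n$, and regard each of them as the space $(C,R_\omega/q(n),\#/a(n),v\mapsto v/n)$. For all $\rho$ and $K$ outside a countable set, these lists converge in law as $n\to\infty$, jointly with the rescaled percolation loops. The limits are the gaskets of $\mathrm{CLE}_6$. They are compact resistance metric spaces, with finite measures of full support and continuous maps to the plane.
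\end{theorem}

Regular variation is automatic for a normalization which gives a non-degenerate limit. It implies that
\begin{equation}\label{e:potter}
c(m/m')^{\zeta/2}\le q(m)/q(m')\le C(m/m')^{2\zeta},\qquad 1\le m'\le m .
\end{equation}
Lemma~\ref{l:degree} will show that the counting measure and the degree measure are interchangeable in Theorem~\ref{t:crit}. Thresholds such as $\rho$ and $K$ are always taken outside the exceptional countable sets.

For $\eps$ a negative power of $2$, tile the plane by squares of side $\eps n$. A site is \emph{$\eps$-important} if, in $\omega$, it has four alternating arms to the boundary of the square of side $3\eps n$ concentric with its tile. This is implied by four arms to distance $4\eps n$, and it implies four arms to distance $\eps n/2$.

\begin{theorem}[Garban, Pete and Schramm \cite{GPS1}]\label{t:piv}
The measure $\theta(n)\sum\delta_{z/n}$, where the sum is over the $\eps$-important sites, converges in law jointly with the rescaled percolation loops. Its limit $\nu^\eps$ is a measurable function of the limiting loops.
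\end{theorem}

In \cite{GPS1} the limit of percolation is encoded by crossing events, which are determined by the loops (see Section~2.3 there). By measurability, the convergences in Theorems~\ref{t:crit} and~\ref{t:piv} hold jointly.

\section{Pivotal sites in the critical window}\label{s:arms}

In Sections~\ref{s:arms} to~\ref{s:conv}, $n$ is large and $\omega^+$ is the set of $p(n)$-open sites. The sites of $\omega^+\setminus\omega$ are called \emph{window sites}. A configuration $\xi$ is \emph{admissible} if $\omega\subset\xi\subset\omega^+$.

Let $\W(z;r,s)$ be the event that $A(z;r,s)$ has two disjoint crossings in $\omega^+$ such that no open path in the annulus meets both. This event depends only on the labels in the annulus, and it passes to smaller annuli. It occurs whenever some admissible configuration has four alternating arms. Its use comes from the following observation.

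\begin{lemma}\label{l:reduce}
Let $\pi$ be a path in $\omega^+\cap D$. There is a path $\pi'$ with the same ends such that:
\begin{enumerate}
\item the window sites of $\pi'$ belong to $\pi$, and its other sites lie in clusters of $\omega\cap D$ met by $\pi$;
\item $\W(y;1,r)$ occurs for every window site $y$ of $\pi'$ such that $\Lambda_r(y)\subset D$ and both parts of $\pi'\setminus\{y\}$ reach distance $r$ from $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among the paths satisfying (1), take one with the fewest window sites. If an open path in $D$ met both parts of $\pi'\setminus\{y\}$, we could use it to bypass $y$.
\end{proof}

We call $\pi'$ a \emph{reduction} of $\pi$ in $D$. The next lemma is a variant of the near-critical stability estimates of \cite{Ke3,DSV,GPS2}.

\begin{lemma}\label{l:arms}
\emph{(i)} For $1\le r\le s\le n$ we have $\Pb(\W(z;r,s))\le C\alpha_4(r,s)$.

\emph{(ii)} For fixed $K$ and $\delta\le1$, the probability that some window site $z\in\Lambda_{Kn}$ satisfies $\W(z;1,\delta n)$ without being $\eps$-important is at most $C_{K,\delta}\,\eps^{2/3}$.
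\end{lemma}

\begin{proof}
(i) Write $w(r,s)$ for the probability. We may assume that $s\ge64r$. Reduce both crossings in the annulus. They remain disjoint, and no open path meets both.

If they have no window site in $A(z;4r,s/4)$, then $\omega$ has four arms in that annulus. Otherwise, let $y$ be such a site at maximal distance from $z$, with $\ell\le|y-z|<2\ell$. Then four independent events occur: $y$ is a window site, $\W(z;r,\ell/2)$ holds, $\W(y;1,\ell/4)$ holds, and $\omega$ has four arms in $A(z;4\ell,s/4)$. The last condition is void if $4\ell\ge s/4$. Hence
\[
w(r,s)\le C\alpha_4(r,s)+C\sum_{2r<\ell\le s/4}\theta(n)\,\ell^2\,w(1,\ell/4)\,w(r,\ell/2)\,\alpha_4(\ell,s).
\]
Suppose that $w\le H\alpha_4$ for all smaller outer radii. By \eqref{e:window}, the right-hand side is then at most $C_1\alpha_4(r,s)\,(1+H^2(s/n)^{2/3})$. Taking $H=2C_1$, the induction closes for $s\le cn$. The range $cn<s\le n$ follows by monotonicity in $s$.

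(ii) We may assume that $\eps\le\delta/100$. Reduce the two crossings of $A(z;1,\delta n)$. If $z$ is not $\eps$-important, they contain a window site $y$ with $\ell\le|y-z|<2\ell$ and $\ell\le4\eps n$. Then $\W(z;1,\ell/2)$, $\W(y;1,\ell/4)$ and $\W(z;4\ell,\delta n)$ occur, the first two being void for $\ell\le2$. By (i) and \eqref{e:window}, this has probability at most $C\eps^{2/3}\alpha_4(\delta n)$. It remains to multiply by $\theta(n)$ and to sum over $z$.
\end{proof}

For a box $Q$ of side $m\le n$, let $M(Q)$ be the number of $z\in Q^{(2)}$ for which $\W(z;1,m/16)$ occurs. The condition is void if $m\le16$. Let $M'(Q)$ be the number of window sites among them.

\begin{lemma}\label{l:moments}
For every $k$ we have $\|M(Q)\|_k\le C_k\,m^2\alpha_4(m)$ and $\|M'(Q)\|_k\le C_k$.
\end{lemma}

\begin{proof}
We use the usual decomposition into disjoint annuli. Let $z_1,\dots,z_k$ be distinct. Put $d_1=m$ and $d_i=m\wedge\min_{j<i}|z_i-z_j|$. Around $z_i$, keep the radii between $1$ and $d_i/16$, except those within a factor $2$ of $|z_i-z_j|$ for some $j>i$. The annuli so obtained are disjoint and contain none of the $z_j$.

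By Lemma~\ref{l:arms} and quasi-multiplicativity, all the $z_i$ are counted in $M(Q)$ with probability at most $C_k\prod_i\alpha_4(d_i)$. Requiring them to be window sites gives a further factor $\theta(n)^k$. Summing successively over $z_k,\dots,z_1$, each sum is at most $C_km^2\alpha_4(m)$. This bounds the factorial moments, and the lemma follows.
\end{proof}

The last lemma of this section says that large clusters of $\omega^+$ consist essentially of large open clusters.

\begin{lemma}\label{l:large}
\emph{(i)} Let $\pi$ be a path in $\omega^+$ whose ends are at distance at least $4r$. If at most $k$ of its window sites $y$ satisfy $\W(y;1,r)$, then $\pi$ meets an open cluster of diameter at least $2r/(k+1)-2$.

\emph{(ii)} Fix $\rho<\delta\le1$. For large $n$, the probability that a given site lies in a cluster of $\omega^+$ of diameter at least $\delta n$, but not in an open cluster of diameter at least $\rho n$, is at most $C_\delta\,\rho^{2/3}\alpha_1(n)$.
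\end{lemma}

\begin{proof}
(i) Reduce $\pi$ in $\T$. The reduction crosses the annulus of radii $r$ and $3r$ around its first end. By Lemma~\ref{l:reduce}, this crossing has at most $k$ window sites. One of the open pieces into which they cut it has the required diameter.

(ii) We may assume that $\rho\le\delta/100$. The case in which the site $v$ is a window site contributes $O(\theta(n)\alpha_1(\delta n))$, which is negligible. Otherwise, reduce a path from $v$ to distance $\delta n/2$. Its first window site $y$ satisfies $\ell\le|y-v|<2\ell$ for some $\ell\le\rho n+1$. Then $v$ has an open arm to distance $\ell/2$, the event $\W(y;1,\ell/4)$ occurs, and $\omega^+$ crosses $A(v;4\ell,\delta n/2)$. These events are independent. The bound follows from Lemma~\ref{l:arms}, (K1) and \eqref{e:window}.
\end{proof}

\section{Resistance estimates}\label{s:res}

\subsection{Estimates at criticality}

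We first turn Theorem~\ref{t:crit} into quantitative bounds, by a standard renormalization. For a box $Q$ of side $m$, consider the families of disjoint open paths in $Q^{(1)}$, each of diameter at least $m/4$. Let $X(Q)$ be the maximum, over these families, of the sum of the resistances in $\omega\cap Q^{(2)}$ between the two ends of each path.

\begin{lemma}\label{l:crit}
\emph{(i)} For every $k$ we have $\|X(Q)\|_k\le C_k\,q(m)$.

\emph{(ii)} The variables $q(m)\,\C_\omega\big(Q^{(5/4)},\T\setminus Q^{(7/4)}\big)$ are tight.
\end{lemma}

\begin{proof}
(i) We first show that $X(Q)/q(m)$ is tight. Condition on a closed circuit around $Q^{(1)}$ in $Q^{(2)}$. By RSW, the conditioned law has a bounded density. By the Harris inequality, it can be coupled below $\omega$, with equality on $Q^{(1)}$. This can only increase $X(Q)$. In the conditioned configuration, the paths lie in clusters contained in $Q^{(2)}$, whose resistance diameters are controlled by Theorem~\ref{t:crit}. The number of paths is tight as well.

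Next, let $L\ge4$ be a power of $2$ with $m'=m/L\ge8$. Cut each path into consecutive pieces of diameter between $m'/4$ and $m'$, and treat the odd and the even pieces separately. The triangle inequality gives
\[
X(Q)\le2\sum_{Q'}X(Q'),
\]
where $Q'$ runs over the $O(L^2)$ boxes of side $m'$ which meet $Q^{(1)}$. The terms have finite range dependence. If the sum is large, then either one term carries a fixed fraction of it, or two independent terms each carry a fraction $c/L^2$. With $f_m(t)=\Pb(X(Q)>tq(m))$, we get from \eqref{e:potter} that
\[
f_m(t)\le CL^2f_{m'}(cL^{\zeta/2}t)+CL^4f_{m'}(ct/L^2)^2 ,
\]
with constants which do not depend on $L$.

Fix $k>4/\zeta$. Choose $L$ such that $CL^2(cL^{\zeta/2})^{-k}\le1/2$, and then $H$ such that $CL^4(c/L^2)^{-2k}H^{-k}\le1/2$. By tightness, choose $t_0$ such that $f_m(t_0)\le H^{-k}$ for all $m$, and $f_m(t_0)=0$ for $m<8L$. Then $f_m(t)\le(t/t_0)^{-k}$ for all $t>0$, by induction on $m$. Indeed, this holds for $t\le Ht_0$ by the choice of $t_0$, and for $t>Ht_0$ by the recursion.

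(ii) The conductance is a sum over the clusters which meet both sets. Whp these clusters lie in $Q^{(K)}$, so their number is tight and Theorem~\ref{t:crit} applies to them. Let $A$ and $B$ be the traces of the two sets on one such cluster. The limiting map to the plane is continuous. So whp $R_\omega(x,y)\ge d:=cq(m)$ for all $x\in A$ and $y\in B$.

Whp we can cover $A$ and $B$ by at most $H$ resistance balls of radius $d/100$, with centers $x_i\in A$ and $y_j\in B$. Let $h_{ij}$ minimize the energy subject to $h_{ij}(x_i)=1$ and $h_{ij}(y_j)=0$. By \eqref{e:basic}, the function $\max_i\min_jh_{ij}$ is at least $0.9$ on $A$, at most $0.1$ on $B$, and has energy at most $H^2/d$.
\end{proof}

\subsection{Upper bounds in the window}

Let $Y(Q)$ be the maximum of $R_{\xi\cap Q^{(40)}}(x,y)$ over all admissible $\xi$ and all $x,y$ which are joined by a path in $\xi\cap Q^{(1)}$.

\begin{proposition}\label{p:upper}
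For every $k$ and every box $Q$ of side $m\le n/8$, we have $\|Y(Q)\|_k\le C_k\,q(m)$.
\end{proposition}

\begin{proof}
Let $\pi'$ be a reduction in $Q^{(2)}$ of the path from $x$ to $y$. It lies in $\xi$, and its window sites lie in $Q^{(1)}$. For $v\in\pi'$, let $d(v)$ be the smaller of the diameters of the two segments which join $v$ to the ends of $\pi'$.

For each $\ell\le4m$, the sites with $\ell\le d(v)<2\ell$ form at most two subpaths of diameter less than $2\ell$. By Lemma~\ref{l:reduce}, each of these has at most $M'_\ell$ window sites, where $M'_\ell$ is the maximum of $M'(Q')$ over the boxes of side $\ell$ which meet $Q^{(2)}$. The window sites cut the subpath into open pieces. The resistance between the ends of a piece is at most $X_\ell$, the maximum of $X(Q')$ over the boxes of side at most $2\ell$ which meet $Q^{(2)}$. Therefore
\[
Y(Q)\le C\sum_{\ell\le4m}(M'_\ell+1)(X_\ell+1).
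\]
For large $k$, Lemmas~\ref{l:moments} and~\ref{l:crit} give $\|M'_\ell\|_{2k}\le C(m/\ell)^{1/k}$ and $\|X_\ell\|_{2k}\le C(m/\ell)^{1/k}q(\ell)$. The Cauchy--Schwarz inequality and \eqref{e:potter} conclude the proof.
\end{proof}

A union bound over boxes gives a modulus of continuity. For fixed $K$ and $\eta$, and for $s$ small enough, whp
\begin{equation}\label{e:modulus}
R_\xi(x,y)\le\eta\,q(n)
\end{equation}
for all admissible $\xi$ and all $x,y\in\Lambda_{Kn}$ which are joined in $\xi$ by a path of diameter at most $sn$.

\subsection{The effect of the small pivotal sites}

For a box $Q$, put $G(Q)=\C_{\omega^+}(Q^{(1)},\T\setminus Q^{(2)})$. We call a minimizer with values in $[0,1]$ a \emph{cutoff function} for $Q$. The hypothesis on $G$ in the next lemma will be verified in Proposition~\ref{p:lower}.

Let $D\subset\Lambda_{Kn}$ be deterministic, and let $P\subset\T$ be determined by $\omega$. Let $\G$ be generated by $\omega$, by the labels in $P$, and possibly by further independent randomness. Let $\xi_0$ be an admissible $\G$-measurable configuration whose window sites lie in $D\cap P$. Let $Z$ be the set of window sites of $D\setminus P$.

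\begin{lemma}\label{l:sprinkle}
Let $16\le r\le n/8$ be a power of $2$. Assume that $\|G(Q)\|_{18}\le C_0/q(m)$ for all boxes of side $m\le r$. Let $A,B\subset\xi_0$ be $\G$-measurable sets at distance more than $2r$, with $A$ finite. Assume that each site of $A\cup B$ lies in a cluster of $\xi_0$ of diameter more than $2r$. Then, for $0<\eta\le1$,
\[
\Pb\Big(\C_{\xi_0\cup Z}(A,B)>(1+\eta)\,\C_{\xi_0}(A,B),\ \text{and no $z\in Z$ satisfies }\W(z;1,r)\Big)\le\frac C\eta\Big(\frac rn\Big)^{1/6},
\]
where $C$ depends only on $K$ and $C_0$.
\end{lemma}

If the assumptions on $A$ and $B$ hold only on an event of $\G$, the same bound holds on that event.

\begin{proof}
We abbreviate $\C_\xi=\C_\xi(A,B)$.

\emph{Step 1: opening one site.} Let $\xi_0\subset\xi\subset\xi_0\cup Z$, and let $h$ be a minimizer for $\C_\xi$. For $z\notin\xi$, let $m=m_\xi(z)$ be the smallest power of $2$, at least $16$, such that at most one cluster of $\xi\cap\Lambda_m(z)$ is adjacent to $z$ and reaches the boundary of $\Lambda_m(z)$. If $m>16$, then $\W(z;1,m/2)$ occurs.

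Suppose that $m\le r$. Let $Q$ and $Q'$ be the boxes of sides $m$ and $m/16$ which contain $z$. We claim that
\begin{equation}\label{e:one}
\C_{\xi\cup\{z\}}-\C_\xi\le2\big(1+Y(Q)G(Q')\big)\,\En_{\xi\cap Q^{(40)}}(h).
\end{equation}
The clusters of $\xi\cap\Lambda_m(z)$ which are adjacent to $z$ and do not reach the boundary are entire clusters of $\xi$. They are too small to meet $A\cup B$, and we call them dead ends. If $z$ is adjacent only to dead ends, the conductance does not change. Otherwise, let $S$ be the remaining adjacent cluster. It meets at most one of $A$ and $B$. Let $c$ be the value of $h$ at a site of $S$, chosen in $A\cup B$ if possible.

Let $\phi$ be a cutoff function for $Q'$. It equals $1$ on $\Lambda_1(z)$ and vanishes outside $\Lambda_{m/4}(z)$. Define $f=h+\phi\,(c-h)$ on $S$, $f=c$ at $z$ and on the dead ends, and $f=h$ elsewhere. Then $f=1$ on $A$ and $f=0$ on $B$, and the edges at $z$ carry no energy. The energy can increase only on the edges of $S$, and
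\[
\En_S(f)\le2\En_S(h)+2\max_S|h-c|^2\,G(Q').
\]
By \eqref{e:basic} we have $\max_S|h-c|^2\le Y(Q)\,\En_{\xi\cap Q^{(40)}}(h)$. This proves \eqref{e:one}.

\emph{Step 2: summing over the sites.} For a box $Q$ of side $m$, put
\[
V(Q)=M(Q)\Big(1+Y(Q)\max_{Q'}G(Q')\Big),
\]
where $Q'\subset Q$ has side $m/16$. Let $V_m$ be the maximum of $V(Q)$ over the boxes of side $m$ which meet $D$. At most $M(Q)$ sites $z\in Q$ have $m_\xi(z)=m$, and the sets $Q^{(40)}$ have bounded overlap. So \eqref{e:one} gives, simultaneously for all $\xi$,
\begin{equation}\label{e:drift}
\theta(n)\sum_{z\in D\setminus\xi:\ m_\xi(z)\le r}\big(\C_{\xi\cup\{z\}}-\C_\xi\big)\le\Sigma\,\C_\xi,\qquad \Sigma:=C\theta(n)\sum_{16\le m\le r}V_m .
\end{equation}
By H\"older's inequality, Lemma~\ref{l:moments} and Proposition~\ref{p:upper}, we have $\|V(Q)\|_6\le Cm^2\alpha_4(m)$. Hence $\E V_m\le C(n/m)^{1/3}m^2\alpha_4(m)$, and $\E\Sigma\le C(r/n)^{1/3}$ by \eqref{e:window}. With $\beta=(r/n)^{1/6}$ we obtain $\Pb(\Sigma>\beta)\le C\beta$.

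\emph{Step 3: opening the sites in order.} For $t\in[0,1]$, put $\xi_t=\xi_0\cup\{z\in Z:U_z\le1/2+t\theta(n)\}$. Given $\G$ and the past, each remaining closed site of $D\setminus P$ is added at rate at most $4\theta(n)$. Freeze the process $\C_{\xi_t}$ as soon as the left-hand side of \eqref{e:drift} exceeds $\beta\,\C_{\xi_t}$. Freeze it also at the first addition of a site $z$ with $m_{\xi_{t-}}(z)>r$, discarding that jump.

The frozen process $\C'_t$ is adapted and non-decreasing, and its drift is at most $4\beta\,\C'_t$. Thus $\E[\C'_1\mid\G]\le e^{4\beta}\C_{\xi_0}$. Markov's inequality, applied to $\C'_1-\C_{\xi_0}$, gives
\[
\Pb\big(\C'_1>(1+\eta)\,\C_{\xi_0}\big)\le C\beta/\eta .
\]
Finally, no freezing takes place if $\Sigma\le\beta$ and no $z\in Z$ satisfies $\W(z;1,r)$.
\end{proof}

\subsection{Lower bounds in the window}

\begin{proposition}\label{p:lower}
For every $k$ and every box $Q$ of side $m\le n$, we have $\|G(Q)\|_k\le C_k/q(m)$.
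\end{proposition}

\begin{proof}
Let $\delta_0$ be a small absolute constant and let $t_1\ge1$. Call a box $Q$ of side $m$ \emph{bad} if $G(Q)>t_1/q(m)$. Let $\mathsf P(m)$ be the statement that this has probability at most $\delta_0$.

We first show that if $\mathsf P(m')$ holds for all $m'\le m$, then
\begin{equation}\label{e:peierls}
\|G(Q)\|_k\le C_k\,t_1/q(m).
\end{equation}
Let $64\le L\le m$ be a power of $2$. Bad boxes of side $m/L$ have finite range dependence. By a Peierls argument, outside an event of probability $Ce^{-cL}$, there is a circuit of good boxes around $Q^{(5/4)}$ in $Q^{(7/4)}$. Take the maximum of their cutoff functions, and set it to $1$ inside the circuit. By \eqref{e:basic} and \eqref{e:potter},
\[
G(Q)\le CL^2t_1/q(m/L)\le CL^{2+2\zeta}\,t_1/q(m).
\]
For $L>m$ the last bound always holds, because $G(Q)\le Cm$. This proves \eqref{e:peierls}.

We now prove $\mathsf P(m)$ for $m\le\eps_0n$, by induction. By Lemma~\ref{l:crit}(ii), fix $t_0$ such that the variables considered there exceed $t_0$ with probability at most $\delta_0/2$. Choose $t_1\ge2t_0$ so large that no box of side at most $2^{11}$ can be bad. The constant $\eps_0$ will be chosen last.

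Let $m>2^{11}$ and $r=m/128$. Let $A$ and $B$ consist of the sites of $Q^{(5/4)}$ and of $\T\setminus Q^{(7/4)}$, respectively, which lie in open clusters of diameter more than $2r$. Apply Lemma~\ref{l:sprinkle} with $D=Q^{(3)}$, $P=\emptyset$, $\xi_0=\omega$ and $\eta=1$. Its hypothesis holds by the induction hypothesis and \eqref{e:peierls}. By Lemma~\ref{l:arms}, some $z\in Z$ satisfies $\W(z;1,r)$ with probability at most $C(m/n)^{2/3}$. So, outside an event of probability
\begin{equation}\label{e:fail}
\delta_0/2+C(t_1)\,(m/n)^{1/6},
\end{equation}
there is no such site, and there is a function $f$ with $f|_A=1$, $f|_B=0$ and $\En_{\omega\cup Z}(f)\le2t_0/q(m)$.

By Lemma~\ref{l:large}(i), applied with $k=0$ and with $4r$ in place of $r$, every path of $\omega\cup Z$ from $Q^{(1)}$ to $\T\setminus Q^{(5/4)}$ then meets $A$. In the same way, every path from $\T\setminus Q^{(2)}$ to $Q^{(7/4)}$ meets $B$. Set $f=1$ on $Q^{(1)}$ and on all sites which can be reached from it in $(\omega\cup Z)\setminus A$. Set $f=0$ on $\T\setminus Q^{(2)}$ and on all sites which can be reached from it in $(\omega\cup Z)\setminus B$. This does not increase the energy. Since $\omega\cup Z=\omega^+$ on $Q^{(3)}$, we obtain $G(Q)\le2t_0/q(m)$.

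For $\eps_0$ small, \eqref{e:fail} is at most $\delta_0$, which closes the induction. A box of side between $\eps_0n$ and $n$ is handled by taking the maximum of the cutoff functions of a bounded number of smaller boxes.
\end{proof}

\section{Convergence of near-critical resistances}\label{s:conv}

\subsection{Compactness}

\begin{proposition}\label{p:compact}
Fix $K,\delta,\eta>0$. There are $\rho$ and $H$ such that, for large $n$, the following holds with probability at least $1-\eta$. Let $\xi$ be any admissible configuration, and let $F_\xi$ be the set of sites of $\Lambda_{Kn}$ whose cluster in $\xi$ has diameter at least $\delta n$.
\begin{enumerate}
\item[(a)] The set $F_\xi$ is covered by $H$ balls of radius $\eta q(n)$ for $R_\xi$. Each ball of radius $2\eta q(n)$ centered in $F_\xi$ has at least $a(n)/H$ sites, all in $\Lambda_{Hn}$ and in open clusters of diameter at least $\rho n$.
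\item[(b)] We have $\#F_\xi\le Ha(n)$. All but $\eta a(n)$ sites of $F_\xi$ lie in open clusters of diameter at least $\rho n$.
\item[(c)] For each $x\in\Lambda_{Kn}$ there is a function equal to $1$ at $x$, vanishing outside $\Lambda_{\delta n}(x)$, whose energy in $\omega^+$ is at most $H/q(n)$.
\end{enumerate}
\end{proposition}

In (a), the ball may of course contain other sites as well.

\begin{proof}
(a) Choose $s\le\delta/8$ so small that \eqref{e:modulus} applies, with $\eta/2$, to paths of diameter $8sn$. The number of window sites $y\in\Lambda_{(K+1)n}$ which satisfy $\W(y;1,sn)$ is tight, by Lemma~\ref{l:arms}. Follow a path in $\xi$ from $x\in F_\xi$ until it reaches distance $4sn$. By Lemma~\ref{l:large}(i), whp it meets an open cluster of diameter at least $\rho n$. So $x$ is within resistance $\eta q(n)/2$ of such a cluster. Theorem~\ref{t:crit} bounds the covering numbers of these clusters, and bounds from below the masses of their balls. This suffices, since $R_\xi\le R_\omega$.

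Part (b) follows from (K1), Lemma~\ref{l:large}(ii) and Markov's inequality. Part (c) follows from Proposition~\ref{p:lower}.
\end{proof}

By (a), a connected subset of $F_\xi$ has resistance diameter at most $H(2\eta q(n)+1)$. By (c), $R_\xi(x,y)\ge q(n)/H$ whenever $x\in\Lambda_{Kn}$ and $|x-y|>\delta n$.

\subsection{Gluing the critical clusters}

Fix $K$ and put $\Lambda=\Lambda_{Kn}$. Let $\hat U_z=U_z$ if $z$ is closed, and let $\hat U_z$ be an independent uniform variable in $(1/2,1]$ if $z$ is open. Then $\hat U$ is independent of $\omega$. The \emph{time} of $z$ is $t(z)=(\hat U_z-1/2)/\theta(n)$.

Let $J_\eps$ be the set of $\eps$-important sites of $\Lambda$ whose time is at most $1$. We call them \emph{switches}. By Theorem~\ref{t:piv}, their rescaled positions and their times converge, jointly with the clusters, to a Poisson process with intensity $2\nu^\eps\otimes dt$ on the limiting region. For $t\le1$ and a set $S$ of switches, put
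\[
\xi(t,S)=\omega\cup\{z\in\Lambda:t(z)<t\}\cup S .
\]

Fix also $\rho,\eps_1>0$, $t'\in(0,1)$ and an integer $j\ge1$. Let $\mathcal V$ consist of $j$ independent uniform sites from each open cluster which meets $\Lambda$ and has diameter at least $\rho n$. The \emph{conductance table} is the finite array
\[
q(n)\,\C_{\xi(t,S)}(x,y),\qquad t\in\{t',1\}\cup t(J_{\eps_1}),\quad S\subset J_{\eps_1},\quad x\ne y\in\mathcal V\cup S .
\]

\begin{proposition}\label{p:table}
The conductance table converges in law, jointly with the clusters of Theorem~\ref{t:crit}, the points of $\mathcal V$, and the positions and times of the switches. Its non-zero entries are bounded away from zero in probability.
\end{proposition}

\begin{proof}
The second assertion follows from Proposition~\ref{p:compact}(a), since whp the clusters concerned lie in a ball of radius $O(n)$.

For the first, let $\eps\le\eps_1/8$, so that $J_{\eps_1}\subset J_\eps$. Put
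\[
\xi^\eps(t,S)=\omega\cup\{z\in J_\eps:t(z)<t\}\cup S .
\]
By \eqref{e:two} and the two-point bound in the proof of Lemma~\ref{l:moments}, the limits of the volume measures and of the pivotal measures have no atoms in the plane. So, for fixed $\eps$, the points of $\mathcal V\cup J_\eps$ are whp at mutual distances of order $n$.

\emph{Step 1: the other window sites are negligible.} Let $P$ be the set of $\eps$-important sites, and $Z$ the set of window sites of $\Lambda\setminus P$. Then
\[
\xi^\eps(t,S)\subset\xi(t,S)\subset\xi^\eps(t,S)\cup Z .
\]
The size of the table is tight and does not depend on $\eps$. Apply Lemma~\ref{l:sprinkle} to each entry, with $D=\Lambda$, $\xi_0=\xi^\eps(t,S)$, $A=\{x\}$, $B=\{y\}$ and $r/n$ small. Its hypothesis on $G$ holds by Proposition~\ref{p:lower}. Then choose $\eps$ so small that whp no $z\in Z$ satisfies $\W(z;1,r)$, by Lemma~\ref{l:arms}(ii). We find that whp each entry is within a factor $1+\eta$ of the corresponding entry for $\xi^\eps$. Since $\eta$ is arbitrary, it remains to prove convergence for fixed $\eps$.

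\emph{Step 2: the points above a switch.} Let $s\ll s'\ll\eps\wedge\delta$. The expected number of switches $z$ for which three distinct open clusters of $A(z;sn,s'n)$ cross this annulus is at most
\[
C\theta(n)\,n^2\alpha_4(sn)\,\alpha_6(sn,s'n)\,\alpha_4(s'n,\eps n)\le C(s/s')^{3/2}.
\]
The two open arms of $z$ already give two such clusters. So whp every site within distance $sn$ of a switch $z$, and in an open cluster of diameter at least $\delta n$, is joined to a neighbor of $z$ by an open path in $\Lambda_{s'n}(z)$. By \eqref{e:modulus}, it is at a small resistance from that neighbor.

Work in a Skorokhod coupling, and pass to a subsequence along which the neighbors of the switches converge in the limiting gaskets. We have shown that the points of the gaskets which lie above the limit of a switch are exactly the limits of its neighbors. If the switch is open, they reduce to a single point.

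\emph{Step 3: gluing is continuous.} Let $\sigma$ be a signed measure of total mass zero on an open cluster $C$. The minimal energy of a flow in $C$ with divergence $\sigma$ is
\[
\mathcal Q_C(\sigma)=-\frac12\sum_{u,v}\sigma(u)\sigma(v)R_\omega(u,v).
\]
Consider a unit flow from $x$ to $y$ in $\xi^\eps(t,S)$. Let $i$ be the vector of its values on the edges at the closed switches of this configuration. It determines the divergence $\sigma_C(i)$ in each open cluster $C$. By Thomson's principle,
\[
R_{\xi^\eps(t,S)}(x,y)=\min_i\Big(\sum_C\mathcal Q_C(\sigma_C(i))+\sum_ei(e)^2\Big).
\]
The constraints say that the flow is conserved at each switch and in each cluster, apart from the source and the sink. We may add the constraint $|i(e)|\le1$, which the unit current satisfies. A cluster carries no current unless it contains or is adjacent to two points of $\mathcal V\cup J_\eps$. So only clusters with diameter of order $n$ matter.

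Along a further subsequence, the minimum is taken over a fixed compact polytope. The coefficients of the $\mathcal Q_C/q(n)$ converge, and the last sum is $O(1)=o(q(n))$. Hence the rescaled resistance converges. By Step 2, its limit is the resistance in the union of the gaskets after identifying, for each switch in $S$ or with time less than $t$, all the points above that switch. This does not depend on the subsequence.
\end{proof}

The limiting entries are thus the increasing limits, as $\eps\to0$, of the conductances in these glued spaces.

\subsection{The degree measure}

The next lemma is needed for the walk in discrete time. Its proof follows the two-step scheme used in high dimensions in \cite{CCF}.

\begin{lemma}\label{l:degree}
On the clusters of Theorem~\ref{t:crit}, the Prokhorov distance between $\deg/(c_0a(n))$ and $\#/a(n)$, for the rescaled resistance metric, tends to zero in probability.
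\end{lemma}

\begin{proof}
Let $E_v$ be the event that $v$ lies in an open cluster of diameter at least $\rho n$. Put $g(v)=(\deg(v)-c_0)\mathbf 1_{E_v}$. We claim that, for every continuous $\psi$ with compact support,
\[
\E\Big[\Big(\sum_v\psi(v/n)g(v)\Big)^2\Big]=o(a(n)^2).
\]
By \eqref{e:two}, the pairs at distance at most $sn$ contribute at most $Csa(n)^2$.

Let $u$ and $v$ be farther apart. Given the increasing event $E_u\cap E_v$, with probability $1-o(1)$ each of them is surrounded by an open circuit at distances between $n^{1/4}$ and $n^{1/2}$. This follows from the Harris inequality and RSW. Condition on the outermost such circuits and on everything outside them. The remaining condition is that $u$ and $v$ are joined to their circuits, and these two events are independent. Under this condition, the mean degree tends to $c_0$ uniformly in the circuit (\cite{Ke2}, see also \cite[Section~5]{GPS1}). Hence $\E[g(u)g(v)]=o(\Pb(E_u\cap E_v))$, which proves the claim.

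So in any subsequential limit, the two measures on the union of the gaskets have the same image in the plane. They are also mutually absolutely continuous. It remains to check that almost every point is the only one above its image. Given $E_v$, whp there is an open circuit around $v$ in $A(v;sn,s'n)$, for $s\ll s'\ll\rho$. Then every site of a large cluster within distance $sn$ of $v$ is joined to $v$ inside $\Lambda_{s'n}(v)$, and \eqref{e:modulus} applies.
\end{proof}

\section{Convergence results for the IPC: proof of Theorems~\ref{t:walk} and~\ref{t:space}}\label{s:ipc}

We use two elementary properties of the invasion. Once it meets $C_\infty(p)$, it adds only $p$-open sites. Also, it adds infinitely many closed sites, since there is no infinite open cluster. So every open neighbor of $\I$ belongs to $\I$, and $\I$ is a cluster of $\omega\cup\I$.

\subsection{The neighborhood of the origin}

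Near the origin the invasion uses labels far above the critical window at scale $N$. We first show that this part is negligible.

\begin{lemma}\label{l:origin}
Fix $\eta>0$. For $\delta$ small enough, whp $\#(\I\cap\Lambda_{\delta N})\le\eta a(N)$, and $R_\I(x,y)\le\eta q(N)$ for all $x,y$ joined by a path in $\I\cap\Lambda_{\delta N}$.
\end{lemma}

\begin{proof}
Let $j_0$ be large. For $j\ge j_0$, put $r_j=2^{j_0-j}\delta N$ and $n_j=r_j/j$. We keep only those $j$ for which $n_j$ exceeds a large constant. The annuli $A_j=A(0;r_j/2,r_j)$ then cover $\Lambda_{\delta N}$, apart from a central ball with $O(\log^2N)$ sites.

By (K2), outside an event of probability $C\sum_{j\ge j_0}e^{-cj}$, each annulus $A(0;r_j/8,r_j/4)$ contains a circuit of $C_\infty(p(n_j))$ around $0$. On this event $\I\setminus\Lambda_{r_j/4}$ is $p(n_j)$-open, for every $j$. By (K1), the expected number of sites of $A_j$ with a $p(n_j)$-open arm of length $n_j$ is at most $Cj^2a(n_j)$. The sum over $j$ is at most $C(j_0)a(\delta N)$. This gives the first assertion.

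Cover $A_j$ by $O(j^2)$ boxes $Q$ with sides in $(n_j/16,n_j/8]$. On each $Q^{(40)}$, the configuration $\xi=\omega\cup\I$ is admissible for the window at scale $n_j$. Define $Y(Q)$ for that window, and let $\kappa(Q)$ be the maximal number of disjoint $p(n_j)$-open paths from $Q$ to the boundary of $Q^{(1)}$.

To each site $v\in Q$ of a path from $x$ to $y$, attach its cluster in $\xi\cap Q^{(1)}$. At most $1+\kappa(Q)$ different clusters are attached to the sites of the path in $Q$. The clusters attached to consecutive sites intersect. Using each cluster at most once, we get
\[
R_\I(x,y)\le C\log^2N+\sum_j\sum_Q(1+\kappa(Q))\,Y(Q).
\]
By Proposition~\ref{p:upper} and \eqref{e:potter}, the double sum has expectation at most $C\sum_jj^2q(n_j)\le C(j_0)\,q(\delta N)$. Since $q(\delta N)/q(N)\to\delta^\zeta$, the lemma follows.
\end{proof}

\subsection{Tightness}\label{s:tight}

Let $\delta$ be as in Lemma~\ref{l:origin}. Whp there is an open circuit $\Gamma\subset\Lambda_{\delta N}$ around $\Lambda_{\delta'N}$. Every site of $\I$ inside $\Gamma$ is joined to $\Gamma$ within $\Lambda_{\delta N}$. So this part of $\I$ has small resistance diameter and small mass.

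Take $n=\delta''N$ so small that whp $\Gamma\subset C_\infty(p(n))$. Then the sites of $\I$ on and outside $\Gamma$ belong to $\omega^+$. They lie in one cluster of the admissible configuration $\omega\cup(\I\cap\omega^+)$, and this cluster is contained in $\I$. Apply Proposition~\ref{p:compact} to it. For each $K$, we find that the rescaled covering numbers and mass of $\I\cap\Lambda_{KN}$ are tight, and that balls of a given radius centered in this set have masses bounded below in probability.

If $x,y\in\I\cap\Lambda_{KN}$ are at distance of order $N$, then one of them is at distance of order $N$ from the origin. Part (c) of the proposition, applied at that point with $\delta$ small, shows that $R_\I(x,y)/q(N)$ is bounded below in probability. So the maps to the plane are equicontinuous.

It remains to compare the two kinds of balls. Whp an open circuit in $\Lambda_{K'N}$ surrounds $\Lambda_{KN}$. The part of $\I$ on and inside that circuit is connected, so the covering bound shows that its resistance diameter is $O(q(N))$ in probability.

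Conversely, by (K2), whp $\I\setminus\Lambda_{KN/8}$ is $p(sKN)$-open, with $s$ not depending on $K$. Take the maximum of the cutoff functions of boxes of side about $sKN$ along the boundary of $\Lambda_{KN/2}$, and set it to $1$ inside. By Proposition~\ref{p:lower}, whp
\[
\C_\I(0,\T\setminus\Lambda_{KN})\le H/q(KN),
\]
where $H$ does not depend on $K$. Since $q(KN)/q(N)\to K^\zeta$, resistance balls of radius $O(q(N))$ lie whp in balls of radius $O(N)$, and \eqref{e:nonexp} holds.

We conclude that the spaces of Theorem~\ref{t:space} are tight. In every subsequential limit the measure has full support. The root is the only point above $0$, and it carries no mass.

\subsection{Identification of the limit}

Fix $0<\delta<K$ and let $F_N=\I\cap A(0;\delta N,KN)$. By the previous subsection, it suffices to prove the convergence in law of $\#F_N/a(N)$, jointly with the rescaled positions and mutual resistances of finitely many uniform sites of $F_N$. We show that these can be read from a conductance table, up to an arbitrarily small error.

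\emph{Step 1: moving the starting point.} Choose $\delta\gg\delta_1\gg\delta_2\gg\delta_3\gg\delta_4$ and put $n=\delta_4N$. By RSW and (K2), whp the following hold:
\begin{enumerate}
\item there is an open circuit $\Gamma\subset\Lambda_{\delta_1N}$ around $\Lambda_{\delta_2N}$;
\item $\Lambda_{\delta_2N}$ contains an open cluster of diameter at least $\delta_3N$, and every such cluster lies in $C_\infty(p(n))$.
\end{enumerate}
Choose one of these clusters uniformly, call it $C_0$, and let $\I'$ be the invasion started from $C_0$. Then $\I'\subset\omega^+$.

After reaching $\Gamma$, an invasion absorbs the open cluster of $\Gamma$ before adding any closed site. From then on, the order in which it adds sites outside $\Gamma$ does not depend on the inside. Hence $\I$ and $\I'$ coincide outside $\Gamma$.

Let $\I''$ be the union of this common part and of the open cluster of $\Gamma$. Let $R^*$ be the resistance in $\I''$ with $\Gamma$ short-circuited. For $x,y$ outside $\Gamma$, both $R_\I(x,y)$ and $R_{\I'}(x,y)$ lie between $R^*(x,y)$ and $R_{\I''}(x,y)$. The unit current for $R^*$ has a divergence on $\Gamma$ whose positive part has mass at most one. It can be corrected by a flow of energy at most $d$, the diameter of $\Gamma$ for $R_\omega$. Therefore
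\[
\sqrt{R_{\I''}(x,y)}\le\sqrt{R^*(x,y)}+\sqrt d .
\]
By \eqref{e:modulus} at scale $N$, the ratio $d/q(N)$ is small when $\delta_1$ is small. So we may replace $\I$ by $\I'$.

\emph{Step 2: ponds and outlets.} An \emph{outlet} is a closed site of $\I'$ whose label exceeds those of all the sites invaded after it. Let $o_1,o_2,\dots$ be the outlets, with labels $\tau_1>\tau_2>\cdots$, and let $o_0$ be a site of $C_0$. Let $\I'_l$ be the set invaded before $o_l$, with $\I'_0=\emptyset$. Apart from $o_l$, all neighbors of $\I'_l$ have labels above $\tau_l$ and are never invaded. This has the following consequences.
\begin{itemize}
\item The outlet $o_l$ is a cut vertex, which separates $\I'_l$ from the rest of $\I'$.
\item The level $\tau_l$ is the lowest at which $o_{l-1}$ is joined to infinity, its own label being ignored.
\item The set $\I'_l$ is the union, over $i\le l$, of the clusters of $o_{i-1}$ in $\{U<\tau_i\}\cup\{o_{i-1}\}$.
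\item Between sites of $(\I'_l\setminus\I'_{l-1})\cup\{o_l\}$, the resistance in $\I'$ equals the resistance in $\{U<\tau_l\}\cup\{o_{l-1},o_l\}$. Indeed, in both graphs the other sites are attached only through $o_{l-1}$ or only through $o_l$.
\end{itemize}
Moreover, $\W(o_l;1,\delta_3N/4\wedge n)$ occurs. One crossing lies in $\I'_l$, which contains $C_0$, and the other lies in the infinite part of $\I'$ beyond $o_l$. No open path meets both, because all neighbors of $\I'_l$ are closed.

\emph{Step 3: localization.} Let $p'=1/2+t'\theta(n)$, where $t'$ is so small that whp two disjoint $p'$-closed circuits surround $\Lambda_{KN}$. Let $o_k$ be the last outlet with label above $p'$. It is adjacent to $C_\infty(p')$, so it is not strictly inside the outer circuit. The later sites are joined to $o_k$ by $p'$-open paths, so they cannot cross the inner circuit. Hence $F_N\subset\I'_k$.

Choose $K\ll K_1\ll K_2\ll K_3$, and put $\Lambda=\Lambda_{K_3N}$. Whp the annuli $A(0;KN,K_1N)$ and $A(0;K_1N,K_2N/4)$ contain circuits of $C_\infty(p')$ around $0$, and $A(0;K_2N,K_3N)$ contains an open circuit around $0$. Then $\I'_k\cup\{o_k\}\subset\Lambda_{K_1N}$. Call an open cluster \emph{huge} if its diameter is at least $K_2N$. For every $p\ge p'$ and every site of $\Lambda_{K_1N}$,
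\begin{equation}\label{e:huge}
\begin{gathered}
\text{the site is joined to infinity by a $p$-open path if and only if}\\
\text{it is joined to a huge cluster by a $p$-open path in $\Lambda$.}
\end{gathered}
\end{equation}
If it is joined to a huge cluster by any $p$-open path, it is also joined to infinity. Finally, by Step 2 and Lemma~\ref{l:arms}(ii), we can choose $\eps_1$ so that whp $o_1,\dots,o_k\in J_{\eps_1}$.

\emph{Step 4: reading the table.} Form the conductance table for $\Lambda$, $\eps_1$ and $t'$, with $\rho$ small and $j$ large. Take $o_0\in\mathcal V$. The pattern of non-zero entries tells which points are connected in each $\xi(t,S)$, and this pattern converges by Proposition~\ref{p:table}.

By \eqref{e:huge}, the outlets are found recursively. If $o_{l-1}$ is joined to a huge cluster in $\xi(t',\{o_{l-1}\})$, then $k=l-1$. Otherwise, $o_l$ is the switch $z\in J_{\eps_1}$ with the smallest time for which $o_{l-1}$ is joined to a huge cluster in $\xi(t(z),\{o_{l-1},z\})$. For $l=1$, the site $o_0$ is open and is omitted from $S$.

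By Step 2, the pattern then tells which clusters of diameter at least $\rho n$ lie in each $\I'_l\setminus\I'_{l-1}$. The resistance in $\I'$ between two points of $\mathcal V\cap\I'_k$ is a sum, over the successive outlets which separate them, of inverses of entries of the table. So all these quantities converge in law, jointly with the clusters.

By Proposition~\ref{p:compact}(b), these clusters contain all of $F_N$ apart from a mass $\eta a(N)$. Uniform sites of $F_N$ can therefore be drawn from $\mathcal V$, up to a small error in total variation, when $j$ is large. All the errors can be made arbitrarily small. So the quantities we started from converge in law, which proves the convergence in Theorem~\ref{t:space}.

\subsection{Proof of Theorems~\ref{t:walk} and~\ref{t:space}, and of Corollary~\ref{c:exp}}

By Lemma~\ref{l:origin} and Proposition~\ref{p:compact}(b), the sites of $\I\cap\Lambda_{KN}$ outside the large open clusters have negligible mass. They change the degrees of a negligible number of other sites. By Lemma~\ref{l:degree}, the convergence of spaces therefore holds with $\deg/(c_0a(N))$ in place of $\#/a(N)$.

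Condition \eqref{e:nonexp} was checked in Section~\ref{s:tight}. Theorem~\ref{t:croydon} now gives the convergence of the walk and the description of $Z^{\IPC}$. The rescaled jumps have size $1/N$, so the limit is continuous and the convergence is locally uniform.

Self-similarity follows by comparing the scales $N$ and $bN$, since $T(bN)/T(N)\to b^{d_w}$. The law of the diffusion at time $1$ has a density with respect to $\mu$ \cite{Ki}, and $\mu(\varphi^{-1}(0))=0$. Hence $Z^{\IPC}_1\ne0$ almost surely. This completes the proof of both theorems, and gives the first limit in Corollary~\ref{c:exp}.

For the second limit, consider the ball of radius $q(N)$ around $0$ for $R_\I$. By Theorem~\ref{t:space}, its volume is of order $a(N)$ in probability. By \eqref{e:nonexp} and the regular variation of $q$, the resistance from $0$ to its complement is of order $q(N)$ in probability. Under these conditions, \cite[Proposition~1.3]{KM} shows that $a(N)\,p^\I_{2\lfloor T(N)\rfloor}(0,0)$ and its inverse are tight. The exponent is therefore $2\cdot(91/48)/d_w$. \qed

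\section{Convergence result for the infinite cluster: proof of Theorem~\ref{t:super}}\label{s:super}

Let $n=L(p)$, so that $C_\infty=C_\infty(p)$ is the infinite cluster of $\omega^+$. There are no outlets here, and we localize the resistances by a logarithmic cutoff.

For $i\ge1$, take the boxes of side in $(n/2,n]$ which meet the boundary of $\Lambda_{(10i+5)n}$. The maximum of their cutoff functions, set to $1$ inside, is a function $g_i$ which equals $1$ on $\Lambda_{10in}$ and vanishes outside $\Lambda_{10(i+1)n-1}$. By Proposition~\ref{p:lower}, $\E\,\En_{\omega^+}(g_i)\le Ci/q(n)$.

For integers $K'\ge2K$, let $\phi=\sum_{K\le i<K'}c_ig_i$, where the $c_i$ are proportional to $1/i$ and sum to $1$. The gradients of the $g_i$ have disjoint supports, so
\begin{equation}\label{e:log}
\E\,\En_{\omega^+}(\phi)\le\frac{C}{q(n)\log(K'/K)} .
\end{equation}
Define $\xi=\xi(1,\emptyset)$ with $\Lambda=\Lambda_{10K'n}$. For $x,y\in\Lambda_{Kn}$, let $h$ be a minimizer for $\C_\xi(x,y)$ with values in $[0,1]$. Using $h\wedge\phi$ as a test function in $\omega^+$ gives
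\begin{equation}\label{e:local}
\C_\xi(x,y)\le\C_{\omega^+}(x,y)\le\C_\xi(x,y)+\En_{\omega^+}(\phi).
\end{equation}

We first root $C_\infty$ at a uniform site of $C_\infty\cap\Lambda_n$, on the event that this set is not empty. Proposition~\ref{p:compact} gives the covering bounds, the mass bounds and the equicontinuity on each $\Lambda_{Kn}$. An open circuit around $\Lambda_{Kn}$ shows, as in Section~\ref{s:tight}, that $C_\infty\cap\Lambda_{Kn}$ has resistance diameter $O(q(n))$ in probability. By \eqref{e:log}, resistance balls of radius $O(q(n))$ lie whp in balls of radius $O(n)$, and \eqref{e:nonexp} holds. So the rooted spaces are tight, and the limiting measures have full support.

The criterion \eqref{e:huge} applies at level $p(n)$, for the same reason as before. It shows that whp the large open clusters which meet $\Lambda_{Kn}$ and lie in $C_\infty$ can be read from a conductance table. These clusters carry almost all the mass, by Proposition~\ref{p:compact}(b). By \eqref{e:log}, \eqref{e:local} and Proposition~\ref{p:table}, the rescaled resistances between their sampled points converge in law. Hence the rooted spaces converge, jointly with $\#(C_\infty\cap\Lambda_n)/a(n)$.

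Let $\Phi$ be a bounded function of a rooted space. Write $\Phi_v$ for its value on the rescaled cluster, rooted at $v$ and translated by $-v$. By translation invariance,
\[
\E[\Phi_0\mid0\in C_\infty]=\frac{\E\big[a(n)^{-1}\sum_{v\in C_\infty\cap\Lambda_n}\Phi_v\big]}{\E\big[a(n)^{-1}\#(C_\infty\cap\Lambda_n)\big]} .
\]
The variables $\#(C_\infty\cap\Lambda_n)/a(n)$ are bounded in $L^2$ by \eqref{e:two}, and their means are bounded below by (K1). So the right-hand side converges when $\Phi$ is continuous. The same identity transfers \eqref{e:nonexp} and the full support to the conditioned law. Lemma~\ref{l:degree} and Theorem~\ref{t:croydon} then give the convergence of the walk, exactly as for the IPC. \qed

\end{document}
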